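\documentclass[12pt,centertags,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}

\def\1{{\bf 1}}
\def\dbar{{\bar\partial}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Pk{{\mathbb P}}
\def\Ok{{\mathcal O}}
\def\F{{\mathscr F}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\NS}{NS}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Residue currents and connectedness of singular sets]{Residue currents and connectedness of singular sets of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
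Let $\F$ be a holomorphic foliation of codimension $q$ and rank at least two on a compact complex manifold $M$, and assume that the determinant of its normal sheaf $N\F$ is ample. From a singular connection we construct a residue current of bidegree $(0,q+1)$. We use it to distribute the class $c_1(N\F)^q$, whose degree is just below the range of Baum-Bott theory, over the pieces of the singular set. It follows that on $\Pk^n$, $n\geq 2q+1$, the union of the singular components of codimension at most $q+1$ is connected in dimension $n-2q-1$. For $q=1$ and $n=3$ this answers a question of Cerveau. Contrary to a recent claim, connectedness fails on other manifolds. In codimension one we prove that the number of connected components of positive dimension is at most the Picard number of $M$, that this bound is sharp, and that there is only one such component if $M$ is homogeneous.
\end{abstract}

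\maketitle

\section{Introduction}

Let $M$ be a compact connected complex manifold of dimension $n$ and let $\F$ be a holomorphic foliation on $M$ of rank $\kappa$ and codimension $q=n-\kappa\geq 1$, with normal sheaf $N\F$; the terminology is fixed in Section~\ref{sec:fol}. By the theorem of Baum and Bott \cite{BB}, the class $c_1(N\F)^{q+1}$ is a sum of residues attached to the connected components of the singular set $\sing\F$. Assume that $\det N\F$ is ample, as it always is on $\Pk^n$. Then this class is non-zero, and so $\sing\F$ has an irreducible component of dimension at least $\kappa-1$.

The residue formula does not tell how such components are placed relative to each other. Cerveau \cite{Cer} asked whether the union of the one-dimensional components of the singular set of a codimension one foliation on $\Pk^3$ is always connected. For non-integrable distributions it need not be, see the discussion in \cite{CCJS}.

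Partial answers are known under assumptions on the singularities. A compact Kupka component of a codimension one foliation on $\Pk^n$ is a complete intersection and the foliation is then a pencil, see \cite{CLN,Bru}. Calvo-Andrade, Molinuevo and Quallbrunn \cite{CMQ} proved that the Kupka set is connected under additional hypotheses on the singular scheme. More recently, Calvo-Andrade, Corr\^ea, Jardim and Seade \cite{CCJS} announced a positive answer to Cerveau's question. They deduce it from the following assertion, \cite[Theorem~1]{CCJS}: if $\det N\F$ is ample, $\kappa\geq 2$ and $\dim \sing\F\leq\kappa-1$, then the union of the components of dimension $\kappa-1$ is connected. This assertion is not correct as stated. In Section~\ref{sec:ex} we give a counterexample of codimension two on $\Pk^4$, and one of codimension one on the blow-up of $\Pk^3$ at a point.

The purpose of this paper is to answer Cerveau's question, in a stronger form that applies in all codimensions, and to find out what remains true on other manifolds. We make no assumption on the type or the dimension of the singularities. Recall that an analytic set $Z$ is \emph{connected in dimension $k$} if $\dim Z_1\cap Z_2\geq k$ whenever the irreducible components of $Z$ are divided into two non-empty groups, with unions $Z_1$ and $Z_2$. The empty set has dimension $-1$, so for $k=0$ this is ordinary connectedness.

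\begin{thm}\label{thm:Pn}
Let $\F$ be a holomorphic foliation of codimension $q$ on $\Pk^n$, where $n\geq 2q+1$, and let $Z$ be the union of the irreducible components of $\sing\F$ of codimension at most $q+1$. Then $Z$ is non-empty and connected in dimension $n-2q-1$, and it meets every irreducible component of $\sing\F$ of dimension at least $q$.

In particular, the singular set of a codimension one foliation on $\Pk^n$, $n\geq 3$, consists of one connected set and finitely many points, and its codimension two part is connected in codimension one.
\end{thm}

For every $n$, both conclusions are one dimension better than what follows from B\'ezout's theorem. The bound $q$ on the dimension of the components cannot be lowered, and $Z$ can be disconnected when $n=2q$, see Example~\ref{ex:quadrics}.

Theorem~\ref{thm:Pn} follows from our main result, which says that the singular set induces a decomposition of $c_1(N\F)^q$. The terms are not supported on the singular set. Instead, each of them is trivial along the part of the singular set that it does not come from.

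\begin{thm}\label{thm:main}
Let $\F$ be a holomorphic foliation of codimension $q$ and rank $\kappa\geq 2$ on a compact complex manifold $M$, and assume that $\det N\F$ is ample. Let $Z_1,\ldots,Z_m$ be analytic subsets of $\sing\F$ whose union contains every irreducible component of $\sing\F$ of dimension at least $\kappa-1$, and assume that $\dim Z_i\cap Z_j\leq\kappa-3$ for $i\neq j$. Then there are classes $\alpha_1,\ldots,\alpha_m\in H^{q,q}(M)$ such that
\begin{itemize}
\item[(i)] $\alpha_1+\cdots+\alpha_m=c_1(N\F)^q$;
\item[(ii)] $\int_V\alpha_i=0$ for each irreducible $q$-dimensional subvariety $V\subset\sing\F$ that is disjoint from $Z_i$;
\item[(iii)] $\alpha_i=0$ if $\dim Z_i<\kappa-1$;
\item[(iv)] $\alpha_i\alpha_j=0$ in $H^{2q,2q}(M)$ if $Z_i\cap Z_j=\emptyset$.
\end{itemize}
\end{thm}

It follows that at most $h^{q,q}(M)$ connected components of $\sing\F$ have dimension $\geq q$, see Corollary~\ref{cor:number}. In codimension one we can be more precise.

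\begin{thm}\label{thm:codim1}
Let $\F$ be a codimension one holomorphic foliation on a compact complex manifold $M$ of dimension $n\geq3$, and assume that $\det N\F$ is ample. Let $m$ be the number of connected components of $\sing\F$ of positive dimension. Then $1\leq m\leq\rho(M)$, where $\rho(M)$ is the Picard number. If every nef and big $\R$-divisor on $M$ is ample, for instance if $M$ is homogeneous, then $m=1$.
\end{thm}

The upper bound is attained for each value of $\rho(M)$, see Example~\ref{ex:blowup}. We do not know whether the bound in Corollary~\ref{cor:number} is sharp for $q\geq2$.

Our method comes from the work of Kaufmann, L\"ark\"ang and Wulcan \cite{KLW}. They use minimal inverses to build a basic connection whose singularities along $\sing\F$ are almost semi-meromorphic in the sense of \cite{AW2}. Its characteristic forms of degree $\ell>q$ then leave pseudomeromorphic residues, to which the dimension principle of \cite{AW1} applies. We carry out this construction for the line bundle $L=\det N\F$, but in degree $\ell=q$. The characteristic form no longer vanishes outside $\sing\F$, but it is divisible by the $L$-valued $q$-form that defines $\F$. The residue $R$ of the quotient is a $(0,q+1)$-current with values in the \emph{negative} line bundle $L^{-1}$. The dimension principle allows us to cut $R$ into $\dbar$-closed pieces, and by Kodaira's vanishing theorem each piece is exact. The classes $\alpha_i$ are built from the primitives.

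The lifting of $c_1(N\F)^q$ to a class with values in $L^{-1}$ over the regular part goes back to \cite{BB}. Druel observed that it extends across singular sets of codimension at least $q+2$, see \cite[Section~2]{DPPT}; our current $R$ is the obstruction to such an extension in general. The passage from a vanishing theorem to connectedness follows the classical pattern of Barth's theorem \cite{Bar}.

\smallskip

Here is the plan of the paper. Sections~\ref{sec:prelim} and~\ref{sec:res} contain the facts about foliations, Dolbeault classes and residue currents that we need. The singular connection and its residues are constructed in Section~\ref{sec:constr}. In Section~\ref{sec:dec} we prove Theorems~\ref{thm:main} and~\ref{thm:Pn}, together with an analogue for higher cohomology. Section~\ref{sec:one} treats codimension one, and the examples are given in Section~\ref{sec:ex}.

\section{Holomorphic foliations, twisted forms and Dolbeault classes}\label{sec:prelim}

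From now on $M$ is a compact connected complex manifold of dimension $n$ with a fixed Hermitian metric.

\subsection{Holomorphic foliations}\label{sec:fol}

A \emph{holomorphic foliation} $\F$ on $M$ is given by a coherent subsheaf $T\F\subset TM$ that is closed under the Lie bracket and has a torsion free quotient $N\F=TM/T\F$. Its \emph{rank} $\kappa$ and \emph{codimension} $q$ are the generic ranks of $T\F$ and $N\F$, respectively. The set $S=\sing\F$ of points where $N\F$ is not locally free is analytic, and $\codim S\geq2$.

Let $L=\det N\F=(\Lambda^qN\F)^{**}$, so that $c_1(N\F)=c_1(L)$. The $q$th exterior power of the projection $TM\to N\F$ is a twisted form
\[
\omega\in H^0(M,\Omega^q_M\otimes L),\qquad\text{and}\qquad \{\omega=0\}=S.
\]
By the Frobenius theorem, near each point of $M\setminus S$ there are coordinates $z$ and a holomorphic frame $e$ of $L$ such that
\begin{equation}\label{eq:frob}
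\omega=dz_1\wedge\cdots\wedge dz_q\otimes e .
\end{equation}
In particular, $\omega\wedge\omega=0$ on $M$. If $M=\Pk^n$, then $L$ is ample, because $\Omega^q_{\Pk^n}(k)$ has no non-zero sections for $k\leq q$.

\subsection{Dolbeault classes of currents}

Dolbeault cohomology can be computed with currents as well as with smooth forms. We write $[A]$ for the class of a $\dbar$-closed current $A$.

\begin{lma}\label{lma:hodge}
Let $A$ be a $\dbar$-closed current on $M$ with values in a Hermitian holomorphic line bundle.
\begin{itemize}
\item[(a)] There is a current $w$ that depends linearly on $A$ and is smooth wherever $A$ is smooth, such that $A-\dbar w$ is a smooth harmonic form. In particular, $A=\dbar w$ if $[A]=0$.
\item[(b)] If $A$ is a scalar $(k,k)$-current that is smooth near an irreducible $k$-dimensional subvariety $V$, then $\int_V[A]=\int_VA$.
\item[(c)] If $A$ and $B$ are scalar $\dbar$-closed currents with disjoint singular supports, then $[A][B]=[A\wedge B]$.
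\end{itemize}
\end{lma}

\begin{proof}
For (a), take $w=\dbar^*GA$, where $G$ is the Green operator of the $\dbar$-Laplacian, and use elliptic regularity. Part (b) follows from (a) and Stokes' theorem on $V$. For (c), write $A=A'+\dbar w$ as in (a). Then $w\wedge B$ is well-defined and $A\wedge B=A'\wedge B+\dbar(w\wedge B)$.
\end{proof}

If $L$ is ample, then $M$ is projective and Kodaira's vanishing theorem says that
\begin{equation}\label{eq:kodaira}
H^k(M,L^{-1})=0\quad\text{for }k<n.
\end{equation}
We refer to \cite{GH} for this and for the hard Lefschetz and Hodge index theorems.

\section{Residue currents}\label{sec:res}

\subsection{Pseudomeromorphic currents}

We use the sheaf of \emph{pseudomeromorphic currents} of Andersson and Wulcan, see \cite{AW1} and \cite[Section~2]{AW2}, only through the following properties. It is preserved by $\partial$, by $\dbar$ and by multiplication with smooth forms. If $\mu$ is pseudomeromorphic and $W$ is an analytic set, then there is a pseudomeromorphic current $\1_W\mu$ with support in $W$, the restriction of $\mu$ to $W$. The operation $\1_W$ is local and commutes with multiplication by smooth forms, and $\1_W\mu=\mu$ if $\mu$ has support in $W$. Finally, we have the \emph{dimension principle}.

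\begin{prop}[{\cite[Corollary~2.4]{AW1}}]\label{prop:dim}
A pseudomeromorphic current of bidegree $(*,k)$ vanishes if its support is contained in an analytic set of codimension greater than $k$.
\end{prop}

\subsection{Almost semi-meromorphic currents}\label{sec:asm}

A current is \emph{almost semi-meromorphic} if it is the direct image under a modification of a principal value current $\eta/f$. Here $f$ is a generically non-vanishing holomorphic section of a line bundle and $\eta$ is a smooth form with values in that bundle. Such currents are pseudomeromorphic. Let $ASM_S$ be the space of almost semi-meromorphic currents on $M$, possibly with values in a vector bundle, that are smooth outside $S$. The following facts are proved in \cite[Section~4]{AW2}, see also \cite[Section~4.2]{KLW}.

An element $a$ of $ASM_S$ is determined by its restriction to $M\setminus S$, and we use the same symbol for both. The space $ASM_S$ is an algebra over the smooth forms. If $a\in ASM_S$, then $\partial a$ and $\dbar a-\1_S\dbar a$ belong to $ASM_S$. The \emph{residue} of $a$ is the pseudomeromorphic current $r(a)=\1_S\dbar a$. Let $\chi$ be a smooth increasing function on $[0,\infty)$ that is $0$ near $0$ and $1$ near $\infty$, and let $\chi_\epsilon=\chi(|\omega|^2/\epsilon)$. Then
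\begin{equation}\label{eq:reg}
a=\lim_{\epsilon\to0}\chi_\epsilon a,\qquad r(a)=\lim_{\epsilon\to0}\dbar\chi_\epsilon\wedge a .
\end{equation}
In particular, for each smooth form $\eta$ on $M$,
\begin{equation}\label{eq:rsmooth}
r(\eta)=0\qquad\text{and}\qquad r(a\wedge\eta)=r(a)\wedge\eta .
\end{equation}

\section{Construction of currents}\label{sec:constr}

In this section $L$ need not be ample. Fix a Hermitian metric on $L$, let $D$ be its Chern connection and let $\Theta$ be the curvature form of $D$. Since $\omega$ is holomorphic, $D\omega$ is a smooth $L$-valued $(q+1,0)$-form on $M$, and
\begin{equation}\label{eq:Domega}
\dbar D\omega=\Theta\wedge\omega .
\end{equation}

\subsection{The connection $D-\beta$ on $M\setminus S$}\label{sec:reg}

All identities in this subsection are between smooth forms on $M\setminus S$. Let $\sigma$ be the \emph{minimal inverse} of $\omega$, i.e., the section of $\Lambda^qTM\otimes L^{-1}$ of pointwise minimal norm such that $\langle\omega,\sigma\rangle=1$. Define a $(1,0)$-form $\beta$ by
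\[
\beta(v)=\langle D\omega,v\wedge\sigma\rangle,\qquad v\in TM .
\]

\begin{lma}\label{lma:beta}
We have $D\omega=\beta\wedge\omega$.
\end{lma}

\begin{proof}
By \eqref{eq:frob}, locally $D\omega=\theta\wedge\omega$, where $De=\theta\otimes e$. At a given point, choose an orthonormal basis $v_1,\ldots,v_n$ of $TM$ such that $v_{q+1},\ldots,v_n$ span $T\F$. Then $\omega$ is a multiple of $v_1^*\wedge\cdots\wedge v_q^*$ and $\sigma$ is a multiple of $v_1\wedge\cdots\wedge v_q$. Hence $\beta(v_j)=\theta(v_j)$ for $j>q$, which means that $(\beta-\theta)\wedge\omega=0$.
\end{proof}

Thus $\omega$ is closed for the $(1,0)$-connection $D-\beta$ on $L$. Its curvature $F=\Theta-d\beta$ therefore satisfies $F\wedge\omega=0$. Let $\widetilde\Theta=\Theta-\dbar\beta$ be the $(1,1)$-part of $F$. Then
\begin{equation}\label{eq:bott}
\dbar\widetilde\Theta=0\qquad\text{and}\qquad\widetilde\Theta\wedge\omega=0 .
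\end{equation}
In the coordinates of \eqref{eq:frob}, the second equation says that $\widetilde\Theta=\sum_{j\leq q}\eta_j\wedge dz_j$ for some $(0,1)$-forms $\eta_j$. It follows that there is a unique $L^{-1}$-valued $(0,q)$-form $\nu$ such that
\[
\widetilde\Theta^q=\nu\wedge\omega .
\]
Up to sign, $\nu$ is the contraction of $\widetilde\Theta^q$ with $\sigma$. We also introduce the $(q,q-1)$-form
\[
\gamma=\beta\wedge\sum_{k=0}^{q-1}\Theta^{q-1-k}\wedge\widetilde\Theta^k .
\]

\begin{lma}\label{lma:forms}
On $M\setminus S$ we have
\[
\dbar\nu=0,\qquad \dbar\gamma=\Theta^q-\nu\wedge\omega,\qquad \gamma\wedge\omega=\Theta^{q-1}\wedge D\omega .
\]
\end{lma}

\begin{proof}
By \eqref{eq:bott}, $\dbar\nu\wedge\omega=\dbar\widetilde\Theta^q=0$. Multiplication by $\omega$ is injective on $(0,q+1)$-forms, so $\dbar\nu=0$. Since $\dbar\beta=\Theta-\widetilde\Theta$, the sum in $\dbar\gamma$ telescopes to $\Theta^q-\widetilde\Theta^q$. Finally, by \eqref{eq:bott} only the term $k=0$ contributes to $\gamma\wedge\omega$, and the last identity follows from Lemma~\ref{lma:beta}.
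\end{proof}

\subsection{The currents $R$ and $Q$ on $M$}

\begin{lma}\label{lma:asm}
The forms $\sigma,\beta,\widetilde\Theta,F,\nu$ and $\gamma$ extend to elements of $ASM_S$.
\end{lma}

\begin{proof}
Choose a smooth modification $\pi\colon M'\to M$ that makes the ideal generated by the coefficients of $\omega$ locally principal. As a section of $\pi^*(\Omega^q_M\otimes L)$, the pullback of $\omega$ is then $f\omega'$, where $f$ is a holomorphic section of a line bundle and $\omega'$ is nowhere zero. The pullback of $\sigma$ is $\sigma'/f$, where $\sigma'$ is the minimal inverse of $\omega'$ and hence smooth. Thus $\sigma\in ASM_S$. The other forms are obtained from $\sigma$ and smooth forms by taking products, contractions and derivatives on $M\setminus S$. They therefore belong to $ASM_S$ by Section~\ref{sec:asm}.
\end{proof}

From now on, derivatives are taken in the sense of currents on $M$. Let
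\[
R=r(\nu)\qquad\text{and}\qquad Q=r(\gamma).
\]
These currents are pseudomeromorphic. The first is $L^{-1}$-valued of bidegree $(0,q+1)$, and the second is scalar of bidegree $(q,q)$.

\begin{prop}\label{prop:RQ}
On $M$ we have
\begin{equation}\label{eq:main}
\dbar\nu=R,\qquad \Theta^q=\nu\wedge\omega-Q+\dbar\gamma,
\end{equation}
and
\begin{equation}\label{eq:RQ}
\dbar R=0,\qquad \dbar Q=R\wedge\omega,\qquad Q\wedge\omega=0 .
\end{equation}
The supports of $R$ and $Q$ lie in the union of the irreducible components of $S$ of dimension at least $\kappa-1$. If $\codim S>q$, then $Q=0$.
\end{prop}

\begin{proof}
The currents $\dbar\nu-R$ and $\dbar\gamma-Q$ belong to $ASM_S$, so they are determined by their restrictions to $M\setminus S$. Thus \eqref{eq:main} follows from Lemma~\ref{lma:forms}. Applying $\dbar$ to \eqref{eq:main} we get the first two identities in \eqref{eq:RQ}. By Lemma~\ref{lma:forms}, $\gamma\wedge\omega$ is smooth on $M$, so $Q\wedge\omega=r(\gamma\wedge\omega)=0$ by \eqref{eq:rsmooth}.

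Both $R$ and $Q$ have support in $S$. Outside the components of dimension at least $\kappa-1$, the set $S$ has codimension at least $q+2$. The last two statements now follow from Proposition~\ref{prop:dim}.
\end{proof}

\section{Decomposition of $c_1(N\F)^q$}\label{sec:dec}

In this section and the next one we assume that $L$ is ample and that $\kappa\geq2$. Then $q+1<n$, so \eqref{eq:kodaira} applies in degrees $q$ and $q+1$. We write $h=c_1(L)=[(i/2\pi)\Theta]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R_i=\1_{Z_i}R$ and $Q_i=\1_{Z_i}Q$, and let $\Sigma=\bigcup_{i\neq j}Z_i\cap Z_j$. By assumption, $\Sigma$ is empty or has codimension at least $q+3$. We claim that
\begin{equation}\label{eq:pieces}
R=\sum_iR_i,\quad Q=\sum_iQ_i,\quad \dbar R_i=0,\quad \dbar Q_i=R_i\wedge\omega,\quad Q_i\wedge\omega=0 .
\end{equation}
Indeed, $R$ and $Q$ have support in $\bigcup Z_i$ by Proposition~\ref{prop:RQ}. Hence $(R_i,Q_i)=(R,Q)$ near each point of $Z_i\setminus\Sigma$, while $(R_i,Q_i)=(0,0)$ outside $Z_i$. In view of \eqref{eq:RQ}, the identities \eqref{eq:pieces} therefore hold on $M\setminus\Sigma$. In each of them, the difference between the two sides is a pseudomeromorphic current of bidegree $(*,k)$ with $k\leq q+2$. It has support in $\Sigma$, so it vanishes by Proposition~\ref{prop:dim}.

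Since $H^{q+1}(M,L^{-1})=0$, Lemma~\ref{lma:hodge}(a) provides $L^{-1}$-valued $(0,q)$-currents $u_i$, smooth outside $Z_i$, such that $\dbar u_i=R_i$. By \eqref{eq:pieces}, the $(q,q)$-current
\begin{equation}\label{eq:A}
A_i=u_i\wedge\omega-Q_i
\end{equation}
is $\dbar$-closed, and it is smooth outside $Z_i$. We let $\alpha_i$ be the class of $(\sqrt{-1}/2\pi)^qA_i$.

The current $\nu-\sum u_i$ is $\dbar$-closed and $H^q(M,L^{-1})=0$, so $\nu-\sum u_i=\dbar w$ for some current $w$. By \eqref{eq:main},
\[
\Theta^q-\sum_iA_i=\Big(\nu-\sum_iu_i\Big)\wedge\omega+\dbar\gamma=\dbar(w\wedge\omega+\gamma),
\]
which proves (i).

Let $V$ be as in (ii). Near $V$, the current $A_i$ is the smooth form $u_i\wedge\omega$. This form is zero at every point of $V$, because $V\subset S=\{\omega=0\}$. Thus (ii) follows from Lemma~\ref{lma:hodge}(b).

If $\dim Z_i<\kappa-1$, then $R_i=0$ and $Q_i=0$ by Proposition~\ref{prop:dim}. Hence $u_i=0$ and $A_i=0$, which proves (iii).

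Finally, assume that $Z_i\cap Z_j=\emptyset$. By Lemma~\ref{lma:hodge}(c), it is enough to show that $A_i\wedge A_j=0$. Since $\omega\wedge\omega=0$ and $Q_i\wedge\omega=0$, we have $A_i\wedge\omega=0$. On $M\setminus Z_j$ we have $A_j=u_j\wedge\omega$ with $u_j$ smooth, so $A_i\wedge A_j=0$ there. By symmetry the same holds on $M\setminus Z_i$, and these two open sets cover $M$. This proves (iv).
\end{proof}

\subsection{Number and dimension of singular components}

\begin{cor}\label{cor:number}
Let $Z_1,\ldots,Z_k$ be the connected components of $\sing\F$ of dimension at least $q$, and let $V_i\subset Z_i$ be irreducible subvarieties of dimension $q$. Then the classes of $V_1,\ldots,V_k$ in $H_{2q}(M,\C)$ are linearly independent, and $k\leq h^{q,q}(M)$. Moreover, $\dim Z_i\geq\kappa-1$ for each $i$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the family of all connected components of $\sing\F$. By (i) and (ii), for $i,j\leq k$,
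\begin{equation}\label{eq:dual}
\int_{V_j}\alpha_i=\delta_{ij}\int_{V_j}h^q .
\end{equation}
The last integral is positive, since $L$ is ample. Hence the classes of the $V_j$ are linearly independent, and so are $\alpha_1,\ldots,\alpha_k$. In particular $\alpha_i\neq0$, so $\dim Z_i\geq\kappa-1$ by (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pn}]
Here $L$ is ample and $\kappa\geq q+1\geq2$. The set $Z$ is the union of the irreducible components of $\sing\F$ of dimension at least $\kappa-1$.

First apply Theorem~\ref{thm:main} with $m=1$ and $Z_1=Z$, so that $\alpha_1=h^q$. By (iii), $Z$ is non-empty. By (ii), it meets every $q$-dimensional subvariety of $\sing\F$, and hence every component of dimension at least $q$.

Next, suppose that $Z=Z_1\cup Z_2$, where $Z_1$ and $Z_2$ are non-empty unions of irreducible components of $Z$ and $\dim Z_1\cap Z_2\leq n-2q-2$. Since $n-2q-2\leq\kappa-3$, Theorem~\ref{thm:main} gives classes $\alpha_1$ and $\alpha_2$ with $\alpha_1+\alpha_2=h^q$. Take an irreducible component of $Z_2$, say of dimension $d\geq n-q-1$. A general linear subspace of codimension $d-q\geq n-2q-1$ avoids $Z_1\cap Z_2$ and meets this component in dimension $q$. We obtain an irreducible $q$-dimensional subvariety $V\subset Z_2$ disjoint from $Z_1$, and so $\int_V\alpha_1=0$. Since $H^{q,q}(\Pk^n)=\C h^q$, it follows that $\alpha_1=0$. By symmetry $\alpha_2=0$, which is a contradiction.
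\end{proof}

\begin{remark}
With hyperplane sections in place of linear subspaces, the same proof works on every $M$ with $h^{q,q}(M)=1$, provided that $\det N\F$ is ample.
\end{remark}

\subsection{Higher cohomology}

Cutting $R$ along disjoint sets amounts to multiplying it by a function that is locally constant near its support. One can also multiply by forms of higher degree. Let $S'$ be the union of the irreducible components of $S$ of dimension at least $\kappa-1$.

\begin{prop}\label{prop:lef}
Let $Z$ be a connected component of $S'$, and assume that $Z$ is a submanifold of dimension $d$. Then $h^{0,j}(Z)\leq h^{q,q+j}(M)$ for $0\leq j\leq\min(\kappa-2,d-q)$.
\end{prop}

\begin{proof}
Let $U$ be a tubular neighborhood of $Z$ with $U\cap S'=Z$. Since $Z$ is projective, each $x\in H^{0,j}(Z)$ can be regarded as a de Rham class on $Z$, and hence on $U$. Let $\xi$ be the $(0,j)$-part of a closed form on $U$ that represents it. Then $\dbar\xi=0$ and $[\xi|_Z]=x$.

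The currents $\xi\wedge R$ and $\xi\wedge Q$ on $U$ have support in $Z$, and we extend them by zero to $M$. Since $q+1+j<n$, by \eqref{eq:kodaira} there is a current $u$ on $M$ with $\dbar u=(-1)^j\xi\wedge R$. By \eqref{eq:RQ}, the current $A=u\wedge\omega-\xi\wedge Q$ is $\dbar$-closed, so it defines a class in $H^{q,q+j}(M)$. By \eqref{eq:main},
\[
\xi\wedge\Theta^q-A=(\xi\wedge\nu-u)\wedge\omega+(-1)^j\dbar(\xi\wedge\gamma)\quad\text{on }U .
\]
The current $\xi\wedge\nu-u$ is $\dbar$-closed on $U$, so it is cohomologous there to a smooth form $v$. Since $v\wedge\omega$ vanishes along $Z$, we conclude that $x\,[\Theta]^q=[A]|_Z$. Thus $h^q\cdot H^{0,j}(Z)$ lies in the image of $H^{q,q+j}(M)$. As $j+q\leq d$, multiplication by $h^q$ is injective on $H^{0,j}(Z)$ by the hard Lefschetz theorem.
\end{proof}

For a codimension one foliation on $\Pk^n$ this gives $h^{0,j}(Z)=0$ for $0<j<\dim Z$, just as for a complete intersection. For instance, a smooth irregular surface in $\Pk^4$ is never a connected component of the singular set of such a foliation, whatever the transverse type.

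\section{Foliations of codimension one}\label{sec:one}

Assume now that $q=1$, so that $n\geq3$. Then $\gamma=\beta$ and $\widetilde\Theta=\nu\wedge\omega$. Moreover $Q=r(\beta)=0$, since $\codim S\geq2$. Let $Z_1,\ldots,Z_m$ be the connected components of $S$ of positive dimension. Theorem~\ref{thm:main} applies to them, and we keep the notation of its proof. Let $W_i\subset H^{2,2}(M)$ be the span of the classes of the $(n-2)$-dimensional irreducible components of $Z_i$.

\begin{lma}\label{lma:BB}
The current $T_i=R_i\wedge D\omega$ is $d$-closed, and $-T_i/4\pi^2$ represents the class $h\alpha_i=\alpha_i^2$. In particular, $h\alpha_i\in W_i$.
\end{lma}

\begin{proof}
The equality $h\alpha_i=\alpha_i^2$ follows from (i) and (iv) in Theorem~\ref{thm:main}. Consider
\[
\Gamma=\beta\wedge(\Theta+F)=\beta\wedge\Theta-\nu\wedge D\omega-\beta\wedge\partial\beta\ \in\ ASM_S,
\]
where we have used that $\beta\wedge\nu\wedge\omega=-\nu\wedge D\omega$. On $M\setminus S$ we have $F\wedge\omega=0$, so $F^2=0$ and $d\Gamma=(\Theta-F)\wedge(\Theta+F)=\Theta^2$ there. Hence $\Theta^2-d\Gamma=-r(\Gamma)$ on $M$. Now $r(\beta\wedge\Theta)=Q\wedge\Theta=0$, and the $(3,1)$-current $r(\beta\wedge\partial\beta)$ vanishes by Proposition~\ref{prop:dim}. By \eqref{eq:rsmooth} we get
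\begin{equation}\label{eq:T}
\Theta^2-d\Gamma=R\wedge D\omega=T_1+\cdots+T_m .
\end{equation}
The $T_i$ have disjoint supports, so each of them is $d$-closed. By \eqref{eq:Domega} and \eqref{eq:A},
\[
\dbar(u_i\wedge D\omega)=T_i-\Theta\wedge A_i,
\]
so $-T_i/4\pi^2$ represents $h\alpha_i$. Finally, the class of a closed current of degree $4$ with support in $Z_i$ comes from $H_{2n-4}(Z_i,\C)$, and this space is spanned by the components of dimension $n-2$.
\end{proof}

\begin{remark}
Let $F_\epsilon$ be the curvature of the smooth connection $D-\chi_\epsilon\beta$ on $L$. Then
\[
F_\epsilon^2=\Theta^2-d\big(2\chi_\epsilon\beta\wedge\Theta-\chi_\epsilon^2\beta\wedge d\beta\big),
\]
and by \eqref{eq:reg} this converges to \eqref{eq:T}. So, up to normalization, $T_i$ is a Baum-Bott current for $c_1^2$ as in \cite{KLW}, computed on the line bundle $L$. The class $\alpha_i$ is thus a square root of the Baum-Bott residue at $Z_i$.
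\end{remark}

\begin{prop}\label{prop:rational}
The classes $\alpha_i$ belong to $\NS(M)\otimes\Q$. Exactly one of the numbers $\int_M\alpha_i^n$ is positive, and the others are negative.
\end{prop}

\begin{proof}
Fix $i$ and consider the following conditions on $x\in H^2(M,\C)$:
\[
hx\in W_i,\qquad \int_Cx=\delta_{ij}\int_Ch\quad\text{for all $j$ and all irreducible curves }C\subset Z_j .
\]
They form a system of affine equations defined over $\Q$. By Lemma~\ref{lma:BB} and \eqref{eq:dual}, $\alpha_i$ is a solution. To see that it is rational, it is enough to show that every real solution $y$ of the homogeneous system is zero.

Since $n\geq3$, multiplication by $h$ is injective on $H^2(M,\C)$. As $hy$ has type $(2,2)$, it follows that $y$ has type $(1,1)$. If $Y$ is an $(n-2)$-dimensional component of some $Z_j$, then $h^{n-3}[Y]$ is a rational multiple of the class of a curve in $Y$. Hence $\int_Myw\,h^{n-3}=0$ for all $w\in W_1+\cdots+W_m$. We may take $w=hy$, and also $w=h^2=\sum h\alpha_j$. Thus
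\[
\int_My^2h^{n-2}=\int_My\,h^{n-1}=0,
\]
and $y=0$ by the Hodge index theorem. So $\alpha_i$ is a rational $(1,1)$-class, and it belongs to $\NS(M)\otimes\Q$.

The form $B(x,y)=\int_Mxy\,h^{n-2}$ on $\NS(M)\otimes\R$ has signature $(1,\rho(M)-1)$. The classes $\alpha_i$ are non-zero by \eqref{eq:dual} and pairwise orthogonal by Theorem~\ref{thm:main}(iv). Moreover $\sum B(\alpha_i,\alpha_i)=B(h,h)>0$. Hence exactly one $B(\alpha_i,\alpha_i)$ is positive and the others are negative. Since $h\alpha_i=\alpha_i^2$, we have $B(\alpha_i,\alpha_i)=\int_M\alpha_i^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim1}]
We have $m\geq1$ by (i) and (iii) in Theorem~\ref{thm:main}. The classes $\alpha_i$ are linearly independent by \eqref{eq:dual}, so $m\leq\rho(M)$ by Proposition~\ref{prop:rational}.

Assume that $m\geq2$ and number the components so that $\int_M\alpha_1^n>0$. For $0\leq t\leq1$, let
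\[
h_t=\alpha_1+t(\alpha_2+\cdots+\alpha_m)\in\NS(M)\otimes\R .
\]
By Theorem~\ref{thm:main}(iv) and Proposition~\ref{prop:rational},
\[
\int_Mh_t^n=\int_M\alpha_1^n+t^n\sum_{i\geq2}\int_M\alpha_i^n\ \geq\ \int_Mh^n>0 .
\]
The class $h_1=h$ is ample. The class $h_0=\alpha_1$ is not, since it has degree zero on the curves in $Z_2$. Hence some $h_t$ lies on the boundary of the ample cone. It is nef with positive top self-intersection, so it is nef and big, but it is not ample.

If $M$ is homogeneous, then every effective divisor can be moved off any given point and is therefore nef. The big cone is open, so it is then contained in the interior of the nef cone, which is the ample cone. Thus $m=1$ in this case.
\end{proof}

\section{Foliations with disconnected singular set}\label{sec:ex}

\begin{ex}\label{ex:quadrics}
Let $n\geq q+2$, let $\lambda_0,\ldots,\lambda_n$ be distinct non-zero complex numbers, and let
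\[
f_j=\sum_{k=0}^n\lambda_k^jx_k^2,\qquad j=0,\ldots,q .
\]
Let $\F$ be the foliation by the fibers of the map $[f_0:\cdots:f_q]\colon\Pk^n\dashrightarrow\Pk^q$. It is defined by the contraction $\omega$ of $\Omega=df_0\wedge\cdots\wedge df_q$ with the Euler vector field.

By the Vandermonde determinant, the zero set $C$ of $\Omega$ consists of the points with at most $q$ non-zero coordinates, so it has pure dimension $q-1$. At a point outside $C$, the form $\omega$ vanishes if and only if all $df_j$ annihilate the Euler field. This happens exactly on $B=\{f_0=\cdots=f_q=0\}$. Again by the Vandermonde determinant, each point of $B$ has at least $q+2$ non-zero coordinates. Hence $B\cap C=\emptyset$, and $B$ is smooth of dimension $n-q-1$. In particular, $\omega$ has no zeros in codimension one, and $\sing\F$ is the disjoint union of $B$ and $C$.

For $n\geq2q+1$ this shows that components of dimension $q-1$ need not meet the set $Z$ in Theorem~\ref{thm:Pn}. For $n=2q$ and $q\geq2$, both $B$ and $C$ have pure dimension $\kappa-1\geq1$. This contradicts \cite[Theorem~1]{CCJS}, already on $\Pk^4$.
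\end{ex}

\begin{ex}\label{ex:blowup}
Given $k\geq1$, choose $d\geq2$ such that $k<2d$ and $k\leq4(d-1)^3$. Consider a Lefschetz pencil of surfaces of degree $d$ in $\Pk^3$, spanned by $f$ and $g$. The form $f\,dg-g\,df$ defines a foliation with $L=\Ok(2d)$. Its singular set consists of the smooth base curve $B$ and the $4(d-1)^3$ nodes of the members of the pencil, which lie outside $B$. Let $\pi\colon M\to\Pk^3$ be the blow-up of $k$ of these nodes, with exceptional divisors $E_1,\ldots,E_k$, and let $\F$ be the induced foliation on $M$.

In suitable coordinates at a node, the defining form is a unit times $d(x^2+y^2+z^2)$. In the chart $y=xs$, $z=xt$ of the blow-up,
\[
d\big(x^2(1+s^2+t^2)\big)=2x\,\big((1+s^2+t^2)\,dx+xs\,ds+xt\,dt\big).
\]
The form in the last parenthesis vanishes exactly on $\{x=1+s^2+t^2=0\}$, and the other two charts are symmetric. Thus the pullback of the defining form vanishes to order one along $E_i$, and the singular set of $\F$ near $E_i$ is a smooth conic $C_i\subset E_i$. If $H$ is the pullback of the hyperplane class, we get
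\[
\det N\F=2dH-\sum_{i=1}^kE_i=(2d-k)H+\sum_{i=1}^k(H-E_i).
\]
This class is ample. Indeed, $\pi$ and the projections from the $k$ nodes embed $M$ in $\Pk^3\times(\Pk^2)^k$, and the hyperplane classes of the factors restrict to $H$ and $H-E_i$.

The one-dimensional part of $\sing\F$ consists of the $k+1$ disjoint curves $\pi^{-1}(B)$ and $C_1,\ldots,C_k$. Since $\rho(M)=k+1$, the bound in Theorem~\ref{thm:codim1} is attained. The classes of Theorem~\ref{thm:main} are $2dH,-E_1,\ldots,-E_k$. For $k=1$ we get a codimension one counterexample to \cite[Theorem~1]{CCJS} on the blow-up of $\Pk^3$ at a point.
\end{ex}

\end{document}
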